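\documentclass{amsart}
\usepackage{amssymb}
\newcommand\Z{\mathbf Z}
\newcommand\R{\mathbf R}
\newcommand\E{\mathbf E}
\newcommand\Nil{\mathcal N}
\newcommand\Zf{\mathcal Z}
\newcommand\eps{\varepsilon}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Prime terms in polynomial progressions]{A positive proportion of the terms of any admissible polynomial progression are simultaneously prime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $P_1,\dots,P_k$ be integer polynomials of degree at most $d$, with non-constant differences and arbitrary constant terms. If there is no local obstruction, Schinzel's hypothesis predicts that $x+P_1(m),\dots,x+P_k(m)$ are all prime for infinitely many $(x,m)$. We prove unconditionally that at least $k/2d$ of them are infinitely often prime together, while each of the others has at most $2d$ prime factors. We also bound the number of prime progressions by $C^k$ times the Bateman--Horn prediction, removing the factor $k!$ from the classical sieve bound. The main point is that each term of the progression can be sieved to a level that does not depend on $k$. The proof combines PET induction and densification with a linear sieve weighted by nilsequences.
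\end{abstract}

\maketitle

\section{Introduction}

In 1958, Schinzel \cite{SS} conjectured that finitely many irreducible polynomials with positive leading coefficients are simultaneously prime infinitely often, unless a congruence prevents it. Bateman and Horn \cite{BH} later predicted how often this happens. In one variable, no case with two or more polynomials is known. The nearest approach is the theorem of Maynard \cite{May}, found independently by Tao, that among $k$ admissible linear forms at least $c\log k$ are infinitely often prime together.

A second variable makes more possible. In this paper a \emph{polynomial progression} of length $k\ge2$ and degree at most $d$ is a family
\[
L_i(x,m)=a_ix+P_i(m),\qquad 1\le i\le k,
\]
where the $a_i$ are positive integers, the $P_i\in\Z[m]$ have degree at most $d$, and $a_jP_i-a_iP_j$ is non-constant whenever $i\ne j$. Its local factors and singular series are
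\[
\beta_p:=\Big(1-\frac1p\Big)^{-k}\frac{|\{(x,m)\in(\Z/p\Z)^2:\prod_iL_i(x,m)\ne0\}|}{p^2},\qquad \mathfrak S:=\prod_p\beta_p .
\]
The product converges, since $\beta_p=1+O(p^{-2})$. The progression is \emph{admissible} if $\mathfrak S>0$.

All $k$ terms of an admissible progression are known to be prime infinitely often in the following cases.
\begin{itemize}
\item[(i)] $d=1$, by work of Green, Tao and Ziegler \cite{GT08,GT10,GT12b,GTZ}.
\item[(ii)] $a_i=1$ and $P_i(0)=0$ for all $i$, by Tao and Ziegler \cite{TZ08}. Here $m$ can be taken polylogarithmic in $x$ \cite{TZ15}; see \cite{Shao} for recent progress in the linear case.
\item[(iii)] $a_i=1$ and every difference $P_i-P_j$ has degree exactly $d$, again by Tao and Ziegler \cite{TZ18}.
\end{itemize}
Case (ii) is transferred from the Bergelson--Leibman theorem \cite{BL}, so the method is confined to patterns that occur in every dense set of integers. Cases (i) and (iii) come from the Gowers uniformity of the primes. For a general progression with $x\le N$, one would need this uniformity in almost all intervals of length $N^{1/d}$. It is proved in \cite{MRSTT} for length $N^{1/3+\eps}$. For the Liouville function length $N^{\eps}$ is available \cite{MRTTZ}, but that argument relies on small prime factors. The difficulty is already pointed out in a footnote to \cite[Remark 1.7]{TZ08}.

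For an arbitrary admissible progression, these results give rather few primes. Fixing $m$ and using \cite{May} gives $c\log k$. If all $a_i=1$, one can find $k^{1/d}$ terms whose differences all have the same degree, absorb their common part into $x$, and apply (iii). Our main result is a bound linear in $k$.

\begin{theorem}[Schinzel's hypothesis for a positive proportion of the terms]\label{main}
Let $L_1,\dots,L_k$ be an admissible polynomial progression of degree at most $d$. Then there are infinitely many pairs of positive integers $x,m$ such that at least $k/2d$ of the numbers $L_i(x,m)$ are prime, and each of the others has at most $2d$ prime factors.
\end{theorem}

\begin{example}
The $n^2$ polynomials $x+im+jm^{10}+2i^2j^2$ with $1\le i,j\le n$ are admissible, as one sees by taking $m=0$. Even after a change of variables, each of (i)--(iii) applies to at most $2n$ of them at once. Theorem \ref{main} makes $n^2/20$ of them prime.
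\end{example}

We find the expected order of magnitude of such pairs, and we can do so with $m$ an arbitrarily small power of $x$. Write $[N]:=\{n\in\Z:1\le n\le N\}$.

\begin{theorem}[Quantitative version]\label{quant}
Let $L_1,\dots,L_k$ be an admissible polynomial progression of degree at most $d$. Fix $0<\theta<1/d$ and $0<\sigma<\theta/2$, and let $N\to\infty$.
\begin{itemize}
\item[(a)] There are $\gg N^{1+\theta}/\log^kN$ pairs $(x,m)\in[N]\times[N^\theta]$ such that no $L_i(x,m)$ has a prime factor below $N^\sigma$ and at least $\theta k/2$ of the $L_i(x,m)$ are prime.
\item[(b)] The number of pairs $(x,m)\in[N]\times[N^\theta]$ for which every $L_i(x,m)$ is prime is at most
\[
\Big(\Big(\frac2\theta\Big)^{k-1}+o(1)\Big)\,\mathfrak S\,\frac{N^{1+\theta}}{\log^kN}.
\]
\end{itemize}
\end{theorem}

To deduce Theorem \ref{main}, take $\theta$ so close to $1/d$ that $\lceil\theta k/2\rceil=\lceil k/2d\rceil$ and $\theta/2>1/(2d+1)$, and take $\sigma>1/(2d+1)$. Only $O(N^{\theta d+\theta})$ pairs have some $L_i(x,m)\le1$, and these may be discarded. In part (b) the conjectured constant is $1$, and the $k$-dimensional Selberg sieve gives $2^kk!$.

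There is also a version for dense sets of primes.

\begin{theorem}[Dense sets of primes]\label{dense}
Let $A$ be a set of primes of relative upper density $\delta>0$. Let $P_1,\dots,P_k\in\Z[m]$ be distinct, of degree at most $d$, with $P_i(0)=0$. Then for infinitely many pairs of positive integers $x,m$, at least $\delta k/2d$ of the numbers $x+P_i(m)$ lie in $A$.
\end{theorem}

\begin{remark}
No Szemer\'edi-type theorem is used in our proofs. Adding one recovers the main theorem of \cite{TZ08}. Indeed, let $v_i(r)\in\Z^d$ be the coefficient vector of $m\mapsto P_i(rm)$. By \cite{BL}, if $H$ is large then every subset of $[H]^d$ of density at least $\delta/2d$ contains $u+v_1(r),\dots,u+v_k(r)$ for some $u$ and some $r\ge1$. Now apply Theorem \ref{dense} to the $H^d$ polynomials $u_1m+\dots+u_dm^d$ with $u\in[H]^d$.
\end{remark}

\begin{remark}
We do not prove Schinzel's hypothesis itself for polynomial progressions, and our proportion deteriorates with the degree. The factor $d$ arises because we sieve in intervals of length $N^{1/d}$. The factor $2$ is the one in the Brun--Titchmarsh inequality. Apart from sieve bounds, the only information about primes that we use is the Siegel--Walfisz theorem.
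\end{remark}

We now describe the proof. A sieve applied to $k$ forms must normally share its level among them, so that each form receives level $N^{O(1/k)}$. The primes then have density $O(1/k)$ in each sifted set, or $O(\log k/k)$ with Maynard's weights. The pseudorandom majorant of \cite{TZ08} has to control far more than $k$ forms, and its level is correspondingly smaller.

We use two sieves. The first is the majorant of \cite{TZ08}. Its only role is to show that a polynomial average of prime-like functions is determined by their correlations with nilsequences on progressions of length about $N^\theta$. The second is the linear sieve, applied on one such progression with a non-negative nilsequence as the weight. A nilsequence has level of distribution one, whatever its step and dimension. So the second sieve has level $N^{\theta-\eps}$, however large $k$ is. It follows that the normalized primes have a dense model of mean $1$ which is bounded by $2/\theta$. A first moment argument then produces $\theta k/2$ prime terms.

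Each ingredient has a history. PET induction with pseudorandom weights is from \cite{TZ08}, following \cite{BL}. Densification is due to Conlon, Fox and Zhao \cite{CFZ}, and was adapted to polynomial averages in \cite{TZ15}. The Type I argument in Section \ref{sieve-sec} is that of Green and Tao \cite{GT12b}; versions for general residue classes and for short intervals appear in \cite{ST,MSTT}. Sieving against structured weights in order to bound a dense model pointwise is an idea of Matom\"aki and Shao \cite{MS}. It was extended to nilsequences by Bienvenu, Shao and Ter\"av\"ainen \cite{BST}, for linear equations in almost twin primes. Our contribution is to carry this out in very short intervals and for polynomial averages, and to exploit the fact that the resulting bound is independent of $k$.

\section{Notation and initial preparation}\label{notation-sec}

Fix an admissible progression $L_1,\dots,L_k$ and exponents $\theta,\sigma$. Increasing $\sigma$ only strengthens Theorem \ref{quant}, so we assume $\theta/3<\sigma<\theta/2$. Put
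\[
\kappa:=\frac2\theta,\qquad \kappa_0:=\frac2\theta\log\Big(\frac\theta\sigma-1\Big)>0 .
\]
Implied constants may depend on all fixed data. From now on the large parameter of Theorem \ref{quant} is called $N'$. Set $a:=a_1\cdots a_k$ and
\begin{gather*}
w:=\tfrac1{10}\log\log\log N',\qquad W:=\prod_{p<w}p,\\
N:=\lfloor N'/W\rfloor,\qquad M:=\lfloor (N')^\theta/aW\rfloor,\qquad z:=(N')^\sigma .
\end{gather*}
Since $\log W\ll w$, a positive integer $q\le W^{O(1)}$ has $O(w/\log w)$ prime factors $p\ge w$. Hence
\begin{equation}\label{few}
\sum_{p\mid q,\ p\ge w}\frac1p=o(1)\qquad\text{whenever } 1\le q\le W^{O(1)}.
\end{equation}

Call a pair $(x_0,m_0)$ with $0\le x_0<W$ and $0\le m_0<aW$ \emph{reduced} if every $b_i:=L_i(x_0,m_0)$ is coprime to $W$. There are $(\mathfrak S+o(1))aW^2(\phi(W)/W)^k$ reduced pairs. For a reduced pair we have
\[
L_i(x_0+Wx,\,m_0+aWm)=W_i\,(x+Q_i(m))+b_i,
\]
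where $W_i:=a_iW$ and $Q_i(m):=(P_i(m_0+aWm)-P_i(m_0))/W_i$. The $Q_i$ are integer polynomials with non-constant differences. Their coefficients and the $b_i$ have size at most $W^{O(1)}$. For large $N'$, the numbers $W_i$ and $W$ have the same prime factors.

Let $X:=\Z/N\Z$, identified with $[N]$. We write $\E$ for an average over a finite set, $\int_XF:=\E_{x\in X}F(x)$, and $T^hF(x):=F(x+h)$. Functions on $X$ are real-valued. Define
\[
\Lambda(F_1,\dots,F_k):=\E_{m\in[M]}\int_X\prod_{i=1}^kT^{Q_i(m)}F_i,
\]
and let $\rho_i$ be the normalized indicator of the sifted set,
\[
\rho_i(x):=\frac{\phi(W)}W(\log N)\,1_{W_ix+b_i\text{ has no prime factor below }z}\qquad(x\in[N]).
\]
All functions on $X$ in this paper are bounded by $N^{o(1)}$, and all shifts are at most $N^{\theta d+o(1)}$. As $\theta d<1$, wraparound in $X$ affects our averages by only $o(1)$.

\subsection*{Limits}
Let $N'$ run through any sequence tending to infinity, choose any reduced pair for each $N'$, and fix a non-principal ultrafilter on the sequence. All limits, and the notation $o(1)$, refer to this ultrafilter. Objects may depend on $N'$ unless they are called \emph{fixed}, and \emph{bounded} means bounded uniformly in $N'$. Since these choices are arbitrary, a numerical bound that holds in the limit for all of them holds asymptotically in the usual sense, uniformly in the reduced pair.

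The theorems of the introduction follow from the next statement.

\begin{theorem}[Dense model with a bound independent of $k$]\label{model}
To each $i\in[k]$ and each function $0\le f\le\rho_i$ one can assign a function $\tilde f:X\to[0,\kappa]$ so that the following hold.
\begin{itemize}
\item[(a)] $\int_X\tilde f=\int_Xf+o(1)$.
\item[(b)] $\tilde\rho_i\ge\kappa_0$ pointwise.
\item[(c)] If $0\le f_i\le\rho_i$ for all $i$, then $\Lambda(f_1,\dots,f_k)=\Lambda(\tilde f_1,\dots,\tilde f_k)+o(1)$.
\end{itemize}
\end{theorem}

\begin{proof}[Proof of Theorems \ref{quant} and \ref{dense}]
Let $f_i(x):=\rho_i(x)1_{W_ix+b_i\text{ prime}}$. By the Siegel--Walfisz theorem, $\int_Xf_i=1+o(1)$. For $j\ge1$ and $u_1,\dots,u_k\in[0,1]$ we have
\[
\sum_{S\subset[k],\,|S|=j}\ \prod_{i\in S}u_i\ \ge\ u_1+\dots+u_k-j+1 .
\]
Indeed, both sides are affine in each variable, and at a vertex of the cube the claim reads $\binom nj\ge n-j+1$. Take $j:=\lceil k/\kappa\rceil$ and $u_i:=\tilde f_i(x+Q_i(m))/\kappa$. Let $\Lambda_S$ be the value of $\Lambda$ with $f_i$ in the positions $i\in S$ and $\rho_i$ in the others. Theorem \ref{model} gives
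\begin{equation}\label{lower}
\sum_{|S|=j}\Lambda_S\ \ge\ \kappa_0^{k-j}\kappa^j\Big(\frac1\kappa\sum_{i=1}^k\int_Xf_i-j+1\Big)-o(1).
\end{equation}
The right-hand side tends to a positive constant. The same theorem gives
\begin{equation}\label{upper}
\Lambda(f_1,\dots,f_k)\le\kappa^{k-1}\int_X\tilde f_1+o(1)=\kappa^{k-1}+o(1).
\end{equation}
Multiplying by $NM(W/(\phi(W)\log N))^k$ turns these averages into counts of pairs in the class of $(x_0,m_0)$. The sum of this factor over all reduced pairs is $(\mathfrak S+o(1))(N')^{1+\theta}/\log^kN'$. So \eqref{lower} proves Theorem \ref{quant}(a). Likewise \eqref{upper} proves part (b), because the prime progressions not counted have a term in $[1,z]$, and there are $O(z(N')^\theta)$ of those.

For Theorem \ref{dense}, let $N'$ run through a sequence along which the upper density is attained. Take $m_0=0$, so that $b_i=x_0$ for all $i$, and put $f_i(x):=\rho_i(x)1_A(Wx+x_0)$. By the pigeonhole principle, some $x_0$ coprime to $W$ has $\int_Xf_i\ge\delta-o(1)$. Apply \eqref{lower} with $j=\lceil\delta k/\kappa\rceil$. This equals $\lceil\delta k/2d\rceil$ when $\theta$ is close to $1/d$.
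\end{proof}

The rest of the paper proves Theorem \ref{model}. Three further fixed parameters are chosen, in this order.
\begin{itemize}
\item An integer $s=s(k,d)\ge2$, the order of the Gowers norm in Lemma \ref{bounded}.
\item An integer $J$, large in terms of $k,d,s$. It bounds the number of shifts of the majorant that occur in any one average.
\item An exponent $\eta>0$, small in terms of $J$ and $\sigma$. The majorant has sieve level $R:=N^\eta$.
\end{itemize}
These may depend very badly on $k$, but none of them affects $\kappa$ or $\kappa_0$.

\section{The three components of the proof}

We first define the structured functions. Put $L:=\lfloor M/\log N\rfloor$, and partition $[N]$ once and for all into intervals with lengths between $L$ and $2L$. For $q\le W^{O(1)}$, a \emph{$q$-cell} is the intersection of one of these intervals with a residue class modulo $q$. We write it as
\[
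C=\{x_C+qn:n\in[Y_C]\},\qquad Y_C\asymp L/q=N^{\theta-o(1)}.
\]
Our conventions for nilmanifolds are in Appendix \ref{nil-app}.

\begin{definition}[Local nilsequences]
Let $\Nil$ be the class of functions $\psi:X\to\R$ with the following property. There are $q\le W^{O(1)}$ and a fixed nilmanifold $G/\Gamma$ of step at most $s-1$ such that, on every $q$-cell $C$,
\[
\psi(x_C+qn)=F_C(g_C^ny_C).
\]
Here $g_C\in G$ and $y_C\in G/\Gamma$ are arbitrary, and the functions $F_C:G/\Gamma\to\R$ have uniformly bounded Lipschitz norms. We write $F\perp\Nil$ if $\int_XF\psi=o(1)$ for every $\psi\in\Nil$.
\end{definition}

The class $\Nil$ contains the constants and is closed under absolute values. It is also closed under sums and products, as one sees by multiplying the moduli and taking the product of the nilmanifolds.

The first component is the sieve of large level. It is proved in Section \ref{sieve-sec}.

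\begin{proposition}[Sieve bounds against local nilsequences]\label{sieve}
Let $i\in[k]$ and let $\psi\in\Nil$ be non-negative. Then
\[
\kappa_0\int_X\psi-o(1)\ \le\ \int_X\rho_i\psi\ \le\ \kappa\int_X\psi+o(1).
\]
\end{proposition}

The second is the sieve of small level, constructed in Section \ref{major-sec}. By a \emph{system} we mean a family of $O(1)$ integer polynomials $R_\alpha$ in $O(1)$ variables, of degree at most $d$, with coefficients of size at most $W^{O(1)}$, such that $R_\alpha-R_\beta$ is non-constant for $\alpha\ne\beta$. The indices $\alpha$ are its \emph{nodes}. A box $\prod_l[U_l]$ is \emph{long} if $N^c\le U_l\le M$ for all $l$, with $c>0$ fixed.

\begin{proposition}[Pseudorandom majorant]\label{major}
There is a function $\nu$ on $X$ with $1\ll\nu\le N^{o(1)}$ and $\rho_i\ll\nu$ for all $i$, such that
\begin{equation}\label{forms}
\E_{u\in B}\int_X\prod_\alpha T^{R_\alpha(u)}\nu=1+o(1)
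\end{equation}
for every system with at most $J$ nodes and every long box $B$.
\end{proposition}

The third component says that $\Nil$ controls $\Lambda$, even for unbounded functions. Its proof occupies Sections \ref{pet-sec} and \ref{dens-sec}.

\begin{proposition}[Counting lemma]\label{count}
Suppose that $|F_i|\ll\nu$ for all $i\in[k]$, and that $F_{i_0}\perp\Nil$ for some $i_0$. Then $\Lambda(F_1,\dots,F_k)=o(1)$.
\end{proposition}

To combine these we use the Loeb probability space $\mathbf X$ on the ultraproduct of the sets $X$; see \cite{Loeb}. A bounded function $F$ on $X$ defines an element of $L^\infty(\mathbf X)$ whose integral is $\lim\int_XF$. Conversely, every element of $L^\infty(\mathbf X)$ with values in a closed interval comes, almost everywhere, from a function on $X$ with values in that interval. Let $\Zf$ be the $\sigma$-algebra generated by $\Nil$. Since $\Nil$ is an algebra containing the constants, it is dense in $L^1(\Zf)$ and in $L^2(\Zf)$.

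\begin{proof}[Proof of Theorem \ref{model}]
Let $0\le f\le\rho_i$, and put $\ell(\psi):=\lim\int_Xf\psi$ for $\psi\in\Nil$. Proposition \ref{sieve}, applied to $|\psi|$, gives $|\ell(\psi)|\le\kappa\|\psi\|_{L^1(\mathbf X)}$. So $\ell$ is integration against some $g\in L^\infty(\Zf)$ with $|g|\le\kappa$. The non-negative elements of $\Nil$ are dense among those of $L^1(\Zf)$. Hence $g\ge0$, and the lower bound in Proposition \ref{sieve} shows that $g\ge\kappa_0$ if $f=\rho_i$.

Let $\tilde f$ be a function on $X$ which represents $g$ and obeys the same bounds. Then $f-\tilde f\perp\Nil$ and $|f-\tilde f|\ll\nu$. This gives (a) and (b). Part (c) follows from Proposition \ref{count}, on replacing the $f_i$ by the $\tilde f_i$ one at a time.
\end{proof}

\section{PET induction}\label{pet-sec}

We need two versions of the induction in \cite[\S5]{TZ08}. They share the same inductive step.

Consider a system $R_\alpha(t,u)$ with a distinguished variable $t\in[U]$, and an average
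\[
I:=\E_{t,u}\int_X\prod_\alpha T^{R_\alpha(t,u)}F_\alpha .
\]
The \emph{distance} between two nodes is the degree in $t$ of the difference of their polynomials. It is zero if the difference does not involve $t$, and it satisfies the ultrametric inequality.

\subsection*{The van der Corput step}
Choose a node $\alpha$, the \emph{pivot}. By translation invariance of $\int_X$, we may subtract $R_\alpha$ from every polynomial. Let $A_0$ be the set of nodes at distance zero from $\alpha$. The \emph{derived system} has two new variables $h,h'$. It keeps the nodes of $A_0$, and replaces each $\beta\notin A_0$ by two nodes $\beta_h,\beta_{h'}$ with polynomials $R_\beta(t+h,u)$ and $R_\beta(t+h',u)$.

This is again a system. The two copies of $\beta$ have non-constant difference because $R_\beta$ involves $t$, and every other difference specializes at $h=h'=0$ to an old one. The same specialization shows that
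\begin{equation}\label{dist}
\text{copies of two nodes at positive distance are at positive distance.}
\end{equation}

Suppose first that the variables range over a long box, that $|F_\beta|\ll\nu$ for all $\beta$, and that $|A_0|\le J$. Replacing $t$ by $t+h$ and averaging over $h\in[U^{1/2}]$ changes $I$ by $O(U^{-1/2}N^{o(1)})=o(1)$. Apply Cauchy--Schwarz with the weight $\prod_{\beta\in A_0}T^{R_\beta}\nu$, whose mean is $1+o(1)$ by \eqref{forms}. We obtain
\begin{equation}\label{vdc}
|I|^2\ll I'+o(1).
\end{equation}
Here $I'$ is the average over the derived system in which the nodes of $A_0$ carry $\nu$, and $\beta_h,\beta_{h'}$ both carry $F_\beta$.

Suppose instead that $|F_\beta|\le1$ for all $\beta$ and that $U=M$. Then $u$ may range over any box, $h,h'$ may range over $[H]$ for any fixed $H$, and the nodes of $A_0$ may be deleted. In this case $|I|^2\le I'+o(1)$.

\subsection*{Weights}
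Let $\mathcal A$ be a set of nodes containing the pivot $\alpha$. The \emph{weight} of $(\mathcal A,\alpha)$ is $(w_1,\dots,w_d)$, where $w_j$ is the number of distinct leading coefficients, with respect to $t$, among those $R_\beta-R_\alpha$ with $\beta\in\mathcal A$ that have degree $j$ in $t$. We compare two weights at the largest index where they differ. This is a well-ordering.

Let $\mathcal A'$ consist of the copies of the nodes in $\mathcal A\setminus A_0$. Suppose that $\gamma\in\mathcal A\setminus A_0$ has minimal distance from $\alpha$, say $e$. Then
\begin{equation}\label{weight}
(\mathcal A',\gamma_h)\text{ has smaller weight than }(\mathcal A,\alpha).
\end{equation}
Indeed, shifting $t$ does not change leading coefficients. Subtracting $R_\gamma(t+h,u)$ therefore leaves $w_j$ unchanged for $j>e$, and lowers $w_e$ by one.

Each step at most doubles the number of nodes, so only finitely many weights can occur at a given step. By K\"onig's lemma, a run of steps with decreasing weights has length bounded in terms of $d$ and the initial number of nodes.

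\begin{lemma}[Counting lemma for bounded functions]\label{bounded}
There is $s=s(k,d)\ge2$ such that Proposition \ref{count} holds whenever all the $F_i$ are bounded.
\end{lemma}

\begin{proof}
We may assume that $|F_i|\le1$. Suppose that $\lim|\Lambda(F_1,\dots,F_k)|>0$. We show that $F:=F_{i_0}$ correlates with an element of $\Nil$.

Start from the system $(Q_i(t))_{i\in[k]}$ and use the bounded form of the step, with $\mathcal A$ the set of all nodes. We maintain a marked node $\beta$ which carries $F$ and is at positive distance from every other node. Let $D$ be the largest distance from $\beta$, which is also the diameter of the system. If $D\ge2$, choose a pivot $\alpha$ at distance $D$ from $\beta$, take the derived system, and mark $\beta_h$. Its distance from $\beta_{h'}$ is $D-1\ge1$, and its other distances are positive by \eqref{dist}. The diameter does not increase.

Suppose that some node $\gamma\notin A_0$ of minimal distance from $\alpha$ is at distance $D$ from $\beta$. Then we use $\gamma_h$ as the next pivot, and the weight decreases by \eqref{weight}. If there is no such node, the ultrametric inequality shows that every node outside $A_0$ is at distance $D$ from $\alpha$, and hence at distance less than $D$ from $\beta$. All these nodes then have the same leading coefficient, so the derived system has diameter less than $D$. Thus we reach $D=1$ after $O_{k,d}(1)$ steps.

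The final average has the form
\[
\E_{u\in[H]^r}\,\E_{t\in[M]}\int_XF\prod_{\gamma=1}^sT^{c_\gamma(u)t+c'_\gamma(u)}G_\gamma,\qquad |G_\gamma|\le1,
\]
where the $c_\gamma$ are non-zero polynomials. By adding factors equal to $1$, we arrange that $s\ge2$ depends only on $k$ and $d$. The limit of this average has a positive lower bound independent of $H$. Some $c_\gamma(u)$ vanishes for only a proportion $O(1/H)$ of the $u$. Taking $H$ large and fixed, we find $u$ for which the inner average is $\gg1$ in magnitude and the integers $c_\gamma=c_\gamma(u)$ are non-zero. Put $q:=\prod_\gamma|c_\gamma|\le W^{O(1)}$ and $Y:=\lfloor L/q\rfloor$.

For $n_1,\dots,n_s\in[Y]$, replace $x$ by $x+q\sum_\gamma n_\gamma$ and $t$ by $t-\sum_\gamma(q/c_\gamma)n_\gamma$. The shift in $t$ is $o(M)$. Averaging over the $n_\gamma$, we obtain
\[
\E_{x,t}\Big|\E_{n\in[Y]^s}F\big(x+q(n_1+\dots+n_s)\big)\prod_{\gamma=1}^sb_{\gamma,x,t}(n)\Big|\gg1,
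\]
where $b_{\gamma,x,t}$ is bounded by $1$ and does not depend on $n_\gamma$.

For given $x$, the arguments of $F$ meet $O(1)$ $q$-cells $C$. Split $F$ accordingly. Extend the $n_\gamma$ to a cyclic group whose order is a large fixed multiple of $Y$; as $s\ge2$, the cutoffs $n_\gamma\in[Y]$ can be absorbed into the functions $b$. Applying Cauchy--Schwarz $s$ times bounds the contribution of $C$ by $O(\|F\|_{U^s(C)})$, where $\|F\|_{U^s(C)}$ is the $U^s[Y_C]$ norm of $n\mapsto F(x_C+qn)$. Each cell arises for $O(Y)$ values of $x$. Therefore $\E_C\|F\|_{U^s(C)}\gg1$.

By the inverse theorem (N1), $F$ correlates with a nilsequence on a positive proportion of the cells. We may use a single nilmanifold, by taking a product. Taking real or imaginary parts and changing signs, we may make each correlation positive. Let $\psi$ equal these nilsequences on these cells and vanish on the others. Then $\psi\in\Nil$ and $\int_XF\psi\gg1$.
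\end{proof}

By a \emph{dual function} we mean a function
\[
\mathcal D=\E_{t\in[U]}\prod_\alpha T^{R_\alpha(t)}F_\alpha,\qquad N^{\theta/3}\le U\le M,\qquad |F_\alpha|\ll\nu,
\]
where $(R_\alpha)$ is a system of at most $\max(k,2^s)$ non-constant polynomials in $t$. The constant $1$ is an example.

\begin{lemma}[$\nu-1$ is orthogonal to a product of two dual functions]\label{orth}
If $\mathcal D_1,\mathcal D_2$ are dual functions, then $\int_X(\nu-1)\mathcal D_1\mathcal D_2=o(1)$.
\end{lemma}

\begin{proof}
Expand the two averages, using variables $u_1$ and $u_2$. Shift both by $t$ and average over $t\in[N^{\theta/4}]$, at a cost of $o(1)$. The result is an average over a system on a long box. Call the nodes coming from $\mathcal D_1$ and $\mathcal D_2$ \emph{active}. The remaining node has polynomial $0$ and carries $\nu-1$. It is at positive distance from every active node.

Apply \eqref{vdc} repeatedly with active pivots, letting $\mathcal A$ be the set of active nodes. After each step the active nodes are those of $\mathcal A'$, and the next pivot is chosen as in \eqref{weight}. Every inactive node carries $\nu$ or $\nu-1$. By \eqref{dist}, there is always a node which carries $\nu-1$ and is at positive distance from all active nodes. Such a node is not in $A_0$, so it is copied at the next step.

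After $O_{k,d,s}(1)$ steps no active nodes remain. We choose $J$ larger than the number of nodes in any system that arises in this way. The final average involves only $\nu$ and $\nu-1$, with at least one factor of the latter. Expanding these factors and using \eqref{forms}, we see that it is $o(1)$. The lemma follows from \eqref{vdc}.
\end{proof}

\section{Densification and the counting lemma}\label{dens-sec}

We first allow one of the factors in Lemma \ref{orth} to be a local nilsequence.

\begin{lemma}\label{orth2}
If $\mathcal D$ is a bounded dual function and $\psi\in\Nil$, then $\int_X(\nu-1)\mathcal D\psi=o(1)$.
\end{lemma}

\begin{proof}
Let $q$ be the modulus of $\psi$, and fix $\eps>0$. Apply the constraint (N2) with $h=(t,2t,\dots,2^{s-1}t)$. It expresses $F_C(g_C^ny_C)$ as a continuous function of the points $g_C^{n+jt}y_C$ with $1\le j<2^s$. The functions $F_C$ lie in a fixed compact subset of $C(G/\Gamma)$. By the Stone--Weierstrass theorem, there are therefore boundedly many bounded functions $G_{l,j}$ on $X$ such that
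\[
\Big|\psi(x)-\sum_l\prod_{j=1}^{2^s-1}G_{l,j}(x+jqt)\Big|\le\eps
\]
whenever $x$ and $x+(2^s-1)qt$ lie in the same $q$-cell.

Average over $t\in[M^{1/2}]$. Then $\psi$ is within $\eps$ of a sum of boundedly many bounded dual functions, outside a set of density $O(qM^{1/2}/L)$. This set contributes $o(1)$, because $\nu\le N^{o(1)}$. By Lemma \ref{orth} and $\int_X\nu=1+o(1)$, the integral in question is $O(\eps)+o(1)$. Let $\eps\to0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{count}]
For $j\in[k]$ we have $\Lambda(F_1,\dots,F_k)=\int_XF_j\mathcal D_j$, where
\[
\mathcal D_j:=\E_{m\in[M]}\prod_{i\ne j}T^{Q_i(m)-Q_j(m)}F_i
\]
is a dual function. We induct on the number of indices $i\ne i_0$ for which $F_i$ is unbounded.

Suppose there are none, so that $\mathcal D:=\mathcal D_{i_0}$ is bounded. Represent $\mathcal D-\E(\mathcal D|\Zf)\in L^\infty(\mathbf X)$ by a bounded function $F$ on $X$. Then $F\perp\Nil$, and Lemma \ref{bounded} gives
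\[
\|\mathcal D-\E(\mathcal D|\Zf)\|_{L^2(\mathbf X)}^2=\lim\int_XF\mathcal D=0 .
\]
So for each fixed $\eps>0$ there is $\psi\in\Nil$ with $\int_X(\mathcal D-\psi)^2\le\eps^2+o(1)$. By Lemmas \ref{orth} and \ref{orth2}, the integral of $\nu-1$ against each of $\mathcal D^2$, $\mathcal D\psi$ and $\psi^2$ is $o(1)$. Hence $\int_X\nu(\mathcal D-\psi)^2\le\eps^2+o(1)$. Since $F_{i_0}\perp\Nil$ and $|F_{i_0}|\ll\nu$, Cauchy--Schwarz gives
\[
\int_XF_{i_0}\mathcal D=\int_XF_{i_0}(\mathcal D-\psi)+o(1)=O(\eps)+o(1).
\]
Letting $\eps\to0$ settles the base case.

Now suppose that $F_j$ is unbounded for some $j\ne i_0$. By Cauchy--Schwarz and Lemma \ref{orth},
\begin{equation}\label{cs}
|\Lambda(F_1,\dots,F_k)|^2\ll\int_X\nu\,\mathcal D_j^2=\int_X\mathcal D_j^2+o(1).
\end{equation}
Let $\mathcal D^*$ be defined like $\mathcal D_j$, with every $F_i$ replaced by $\nu$. Then $|\mathcal D_j|\le K\mathcal D^*$ for some fixed $K$, and \eqref{forms} gives $\int_X(\mathcal D^*-1)^2=o(1)$. Let $G$ be the truncation of $\mathcal D_j$ to $[-K,K]$. We have $|\mathcal D_j-G|\le K|\mathcal D^*-1|$, and therefore
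\[
\int_X\mathcal D_j^2=\int_XG\,\mathcal D_j+o(1).
\]
The last integral is $\Lambda$ with $F_j$ replaced by the bounded function $G$. It is $o(1)$ by the induction hypothesis, and \eqref{cs} completes the proof.
\end{proof}

\section{The pseudorandom majorant}\label{major-sec}

In this section we prove Proposition \ref{major}. Fix a smooth even function $\chi$ supported on $[-1,1]$, with $\chi(0)\ne0$ and $\int_0^1|\chi'|^2=1$. For integers $n$ coprime to $W$, put
\[
\nu_*(n):=\frac{\phi(W)}W\log R\,\Big(\sum_{e\mid n}\mu(e)\chi\Big(\frac{\log e}{\log R}\Big)\Big)^2,
\]
and define
\[
\nu(x):=\frac1{k+1}\Big(1+\sum_{i=1}^k\nu_*(W_ix+b_i)\Big)\qquad(x\in[N]).
\]
We take $\eta<\min(\sigma,1/(4J+2))$. Since $R<z$, we have $\rho_i\ll\nu$. The divisor bound gives $\nu\le N^{o(1)}$, and clearly $\nu\gg1$.

We use the following case of \cite[Proposition 10.1]{TZ08}. Let $\ell_\alpha(x)=A_\alpha x+B_\alpha$ be at most $J$ integer linear forms. Suppose that $W\mid A_\alpha$, that $B_\alpha\equiv1\pmod W$, and that no $A_\alpha$ has a prime factor in $[w,R^{\log R}]$. Let $\mathcal B$ be the set of primes in this interval which divide $\Delta:=\prod_{\alpha<\beta}(A_\alpha B_\beta-A_\beta B_\alpha)$. Then, uniformly in the coefficients,
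\begin{equation}\label{corr}
\E_{x\in[N]}\prod_\alpha\nu_*(\ell_\alpha(x))=1+o(1)+O\Big(\exp\Big(C\sum_{p\in\mathcal B}\frac1p\Big)-1\Big),\qquad C=C(J).
\end{equation}
The condition $B_\alpha\equiv1$ can be weakened to $(B_\alpha,W)=1$. Indeed, multiplying $\ell_\alpha$ by a prime larger than $R^{\log R}$, chosen in a suitable class modulo $W$, changes neither $\nu_*(\ell_\alpha(x))$ nor $\mathcal B$.

Expand the definition of $\nu$ in \eqref{forms}. Each term is an average over $u\in B$ of the left-hand side of \eqref{corr}, with $\ell_\alpha(x)=W_{i_\alpha}(x+R_\alpha(u))+b_{i_\alpha}$. Since the differences $R_\alpha-R_\beta$ are non-constant, $\Delta=\Delta(u)$ is a non-zero polynomial of bounded degree, with coefficients of size at most $W^{O(1)}$. By \eqref{few}, the primes dividing all its coefficients contribute $o(1)$ to $\sum_{p\in\mathcal B}1/p$.

Let $\mathcal B'(u)$ be the set of remaining primes in $\mathcal B$. Adding them in increasing order and using Mertens' theorem, we get
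\[
\exp\Big(C\sum_{p\in\mathcal B'(u)}\frac1p\Big)-1\ll\sum_{p\in\mathcal B'(u)}\frac{\log^Cp}p .
\]
By the Schwartz--Zippel lemma, a given prime lies in $\mathcal B'(u)$ for a proportion $O(1/p+N^{-c})$ of the $u\in B$. The average of the right-hand side is therefore
\[
\ll\sum_{w\le p\le R^{\log R}}\frac{\log^Cp}p\Big(\frac1p+N^{-c}\Big)=o(1).
\]
This proves \eqref{forms}, and with it Proposition \ref{major}.

\section{Sieving with a nilsequence weight}\label{sieve-sec}

It remains to prove Proposition \ref{sieve}. In the next two lemmas $Y=N^{\theta-o(1)}$ and $\psi(n)=F(g^ny)$, where $F$ is a real function of bounded Lipschitz norm on a fixed nilmanifold of step at most $s-1$. All estimates are uniform in $F$, $g$ and $y$.

\begin{lemma}[Nilsequences have level of distribution one]\label{level}
There is a positive integer $q_0\le\log^{O(1)}Y$ such that, for each fixed $\eps>0$,
\[
\sum_{\substack{e\le Y^{1-\eps}\\(e,q_0)=1}}\max_{r\bmod e}\ \sum_{c\bmod q_0}
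\Big|\sum_{\substack{n\in[Y],\ n\equiv c\ (q_0)\\ n\equiv r\ (e)}}\psi(n)-\frac1e\sum_{\substack{n\in[Y]\\ n\equiv c\ (q_0)}}\psi(n)\Big|\ll\frac Y{\log^3Y}.
\]
\end{lemma}

\begin{proof}
Apply the factorization (N4) with a large fixed exponent $B$. This provides $K\ge\log^4Y$, the modulus $q_0$, and $O(K^3)$ progressions $P$. On each $P$ write
\[
\psi(n)=c_P+\psi_P(n)+O(1/K),
\]
where $c_P$ is the integral of $F_P$ and $\psi_P(n):=F_P(g_P(n)\Gamma_P)-c_P$. The constants $c_P$ contribute $O(K^3Y^{1-\eps})$ to the sum in the lemma, and the errors $O(1/K)$ contribute $O(Y\log Y/K)$. So it is enough to prove, for each $P$ and each $1\le E\le Y^{1-\eps}$, that
\begin{equation}\label{typeI}
\sum_{\substack{E\le e<2E\\(e,q_0)=1}}\max_{r\bmod e}\Big|\sum_{n\in P,\ n\equiv r\ (e)}\psi_P(n)\Big|\le K^{-4}Y .
\end{equation}
The case $E=1$ of \eqref{typeI} also handles the subtracted terms.

Suppose that \eqref{typeI} fails. In what follows, the exponents $O(1)$ do not depend on $B$. Each summand is $O(Y/E)$, so $\gg K^{-4}E$ of the summands are $\gg K^{-4}Y/E$. For each corresponding $e$ there are $r_e=O(Y)$ and $Y_e\ge K^{-O(1)}Y/E$ such that $(g_P(r_e+q_0en)\Gamma_P)_{n\in[Y_e]}$ is not $K^{-O(1)}$-equidistributed.

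Apply (N5) to these sequences. By the pigeonhole principle, the same non-trivial horizontal character $\xi$, of size at most $K^{O(1)}$, occurs for all $e$ in a set $\mathcal E$ with $|\mathcal E|\ge K^{-O(1)}E$. Write $\xi(g_P(n))=\sum_{j<s}\alpha_jn^j$. Examining the coefficient of $n^j$ in $\xi(g_P(r_e+q_0en))$, we find that
\begin{equation}\label{coeff}
\Big\|s!\,(q_0e)^j\sum_{i\ge j}\binom ij\alpha_ir_e^{\,i-j}\Big\|_{\R/\Z}\le K^{O(1)}(E/Y)^j\qquad(e\in\mathcal E,\ 1\le j<s).
\end{equation}

We claim that there is a positive integer $l\le K^{O(1)}$ such that
\begin{equation}\label{claim}
\|l\alpha_j\|_{\R/\Z}\le K^{O(1)}Y^{-j}\qquad(1\le j<s).
\end{equation}
We argue by downward induction. Suppose that $l$ works for all indices larger than $j$. After multiplication by $l$, each term of \eqref{coeff} with $i>j$ lies within $K^{O(1)}(E/Y)^j$ of an integer. Hence, with $l':=s!\,q_0^jl$,
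\[
\|l'\alpha_je^j\|_{\R/\Z}\le K^{O(1)}(E/Y)^j\qquad(e\in\mathcal E).
\]
By (N6), the sums of $2^j+1$ of these powers $e^j$ take at least $K^{-O(1)}E^j$ distinct values $v\ll E^j$. Each of them satisfies $\|l'\alpha_jv\|_{\R/\Z}\le K^{O(1)}(E/Y)^j$. As $E/Y\le Y^{-\eps}$, this bound is smaller than any fixed power of $1/K$. So (N7) applies, and gives \eqref{claim} for the index $j$, with $l$ replaced by a multiple of $l'$ of size at most $K^{O(1)}$. This proves the claim.

By \eqref{claim}, the sequence $\exp(2\pi i\,l\xi(g_P(n)))$ varies by at most $1/2$ on an initial interval of length $K^{-O(1)}Y$. It comes from a function on $G_P/\Gamma_P$ of mean zero and Lipschitz norm at most $K^{O(1)}$. For large $B$ this contradicts the total $K^{-B}$-equidistribution of $g_P$.
\end{proof}

\begin{lemma}[Sieve bounds on one cell]\label{cell}
Suppose also that $\psi\ge0$. Let $A\le W^{O(1)}$ be a positive multiple of $W$, and let $b$ be any integer coprime to $A$. Let $S$ be the sum of $\psi(n)$ over those $n\in[Y]$ for which $An+b$ has no prime factor below $z$. Then
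\[
\kappa_0\sum_{n\in[Y]}\psi(n)-o(Y)\ \le\ \frac{\phi(W)}W(\log N)\,S\ \le\ \kappa\sum_{n\in[Y]}\psi(n)+o(Y).
\]
\end{lemma}

\begin{proof}
Take $q_0$ from Lemma \ref{level}, and let $q_1$ be the product of the primes dividing $q_0$ but not $A$. We sift the numbers $An+b$, with weights $\psi(n)1_{(An+b,q_1)=1}$, by the primes $p<z$ not dividing $Aq_0$. The sifted sum is $S$. Let $Z$ be the total weight. The sieve has density $1/p$ at each sifting prime, and by Lemma \ref{level} its remainders up to level $Y^{1-\eps}$ sum to $O(Y/\log^3Y)$. By Mertens' theorem and \eqref{few},
\[
V:=\prod_{p<z,\ p\nmid Aq_0}\Big(1-\frac1p\Big)=(1+o(1))\frac{e^{-\gamma}}{\sigma\log N}\cdot\frac W{\phi(W)}\cdot\frac{q_1}{\phi(q_1)},
\]
where $\gamma$ is Euler's constant. Put $\tau:=(1-\eps)\theta/\sigma$, which lies in $(2,3)$ for small $\eps$. The linear sieve \cite[Chapter 12]{FI} gives
\begin{align*}
S&\le\Big(\frac{2e^\gamma}\tau+o(1)\Big)ZV+O\Big(\frac Y{\log^3Y}\Big),\\
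S&\ge\Big(\frac{2e^\gamma\log(\tau-1)}\tau-o(1)\Big)ZV-O\Big(\frac Y{\log^3Y}\Big).
\end{align*}
As $\eps\to0$, we have $2/\sigma\tau\to\kappa$ and $2\log(\tau-1)/\sigma\tau\to\kappa_0$. So it remains to show that $Zq_1/\phi(q_1)=\sum_{n\in[Y]}\psi(n)+o(Y)$. Equivalently, we need
\begin{equation}\label{lam}
\E_{n\in[Y]}(\lambda(n)-1)\psi(n)=o(1),\qquad\text{where }\lambda(n):=\frac{q_1}{\phi(q_1)}1_{(An+b,q_1)=1}.
\end{equation}

Every prime factor of $q_1$ is at least $w$ and does not divide $A$. The vertices of a random $s$-dimensional parallelepiped modulo $p$ are uniform and pairwise independent. So the mean, over parallelepipeds modulo $q_1$, of the product of $\lambda$ over any given set of vertices is
\[
\prod_{p\mid q_1}\big(1+O(p^{-2})\big)=1+O(1/w).
\]
Since $q_1\le\log^{O(1)}Y$, the same holds for parallelepipeds in $[Y]$, up to $o(1)$. Expanding the Gowers norm gives $\|\lambda-1\|_{U^s[Y]}=o(1)$. Also $\E_{n\in[Y]}|\lambda(n)-1|\ll1$. Now \eqref{lam} follows from (N3).
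\end{proof}

\begin{proof}[Proof of Proposition \ref{sieve}]
Let $q$ be the modulus of $\psi\in\Nil$. On a $q$-cell $C$ we have $W_i(x_C+qn)+b_i=An+b$, with $A=W_iq$ and $b=W_ix_C+b_i$. If $(A,b)=1$, we apply Lemma \ref{cell}. Otherwise $b$ is divisible by a prime $p\ge w$ which divides $q$, and $\rho_i$ vanishes on $C$. By \eqref{few}, cells of the second kind cover only $o(N)$ points. Summing over the cells gives the proposition.
\end{proof}

This completes the proof of Theorem \ref{model}, and hence of Theorems \ref{main}, \ref{quant} and \ref{dense}.

\appendix

\section{Results quoted from the theory of nilsequences}\label{nil-app}

A nilmanifold is a quotient $G/\Gamma$ of a connected, simply connected nilpotent Lie group by a lattice. A fixed nilmanifold is given a fixed smooth metric, and Lipschitz norms include the supremum norm. We follow \cite{GT10} for the norms $U^s[Y]$. We follow \cite{GT12a} for polynomial sequences, rational Mal'cev bases, horizontal characters and (total) $\delta$-equidistribution. Horizontal characters are lifted to homomorphisms $G\to\R$ that are integer-valued on $\Gamma$. In (N1)--(N4), nilmanifolds have step at most $s-1$.

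\smallskip\noindent\textbf{(N1) Inverse theorem} \cite{GTZ}.
For each $\delta>0$ there are finitely many nilmanifolds and constants $c,C>0$ with the following property. If $|f|\le1$ and $\|f\|_{U^s[Y]}\ge\delta$, then $|\E_{n\in[Y]}f(n)\overline{F(g^ny)}|\ge c$ for some nilsequence on one of these nilmanifolds with $\|F\|_{\mathrm{Lip}}\le C$.

\smallskip\noindent\textbf{(N2) Parallelepiped constraint} \cite[Proposition 11.5]{GT10}.
There are a compact set $\Sigma\subset(G/\Gamma)^{2^s-1}$ and a continuous map $\Phi:\Sigma\to G/\Gamma$ with the following property. For all $g\in G$, $y\in G/\Gamma$, $n\in\Z$ and $h\in\Z^s$, the point $(g^{n+\omega\cdot h}y)_{\omega\in\{0,1\}^s\setminus\{0\}}$ lies in $\Sigma$, and $\Phi$ maps it to $g^ny$.

\smallskip\noindent\textbf{(N3) Nilsequences obstruct uniformity} \cite[Corollary 11.6]{GT10}.
Suppose that $\E_{n\in[Y]}|f(n)|\le1$, that $\|F\|_{\mathrm{Lip}}\le C$, and that $|\E_{n\in[Y]}f(n)F(g^ny)|\ge\delta$. Then $\|f\|_{U^s[Y]}\gg_{G/\Gamma,C,\delta}1$.

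\smallskip\noindent\textbf{(N4) Factorization} (\cite[Theorem 1.19]{GT12a}, in the form derived in \cite[\S2]{GT12b}).
Let $\psi(n)=F(g^ny)$, with $F$ of bounded Lipschitz norm on a fixed nilmanifold, and fix $B>0$. Then there are $\log^4Y\le K\le\log^{O_B(1)}Y$, an integer $q_0\le K$, and a partition of $[Y]$ into $O(K^3)$ progressions $P$ of step $q_0$, such that
\[
\psi(n)=F_P(g_P(n)\Gamma_P)+O(1/K)\qquad(n\in P).
\]
Here $G_P/\Gamma_P$ has bounded dimension and a $K^{O(1)}$-rational Mal'cev basis. The function $F_P$ is bounded and has Lipschitz norm at most $K^{O(1)}$. The sequence $g_P$ is polynomial of degree less than $s$, and is totally $K^{-B}$-equidistributed on $[Y]$. The exponents $O(1)$ are independent of $B$.

\smallskip\noindent\textbf{(N5) Quantitative Leibman theorem} \cite[Theorem 2.9]{GT12a}.
Let $G/\Gamma$ have bounded dimension and a $1/\delta$-rational Mal'cev basis. Let $g$ be a polynomial sequence of degree less than $s$ which is not $\delta$-equidistributed on $[Y]$. Then there is a non-trivial horizontal character $\xi$, of size $O(\delta^{-O(1)})$, such that $\xi(g(n))=\sum_{j<s}\beta_jn^j$ satisfies $\|s!\beta_j\|_{\R/\Z}\ll\delta^{-O(1)}Y^{-j}$ for $1\le j<s$.

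\smallskip\noindent\textbf{(N6) Sums of powers} \cite[Lemma 3.3]{GT12b}.
Let $\mathcal E\subset[E]$ have at least $\delta E$ elements. Then $\gg_j\delta^{O_j(1)}E^j$ integers are sums of $2^j+1$ $j$-th powers of elements of $\mathcal E$.

\smallskip\noindent\textbf{(N7) Vinogradov's lemma} \cite[Lemma 3.2]{GT12a}.
Let $0<\delta<1/2$ and $\eps\le\delta/4$. Suppose that $\|\alpha v\|_{\R/\Z}\le\eps$ for at least $\delta V$ values $v\in[V]$. Then $\|l\alpha\|_{\R/\Z}\ll\delta^{-O(1)}\eps/V$ for some positive integer $l\ll\delta^{-O(1)}$.

\begin{thebibliography}{99}

\bibitem{BH} P. T. Bateman and R. A. Horn, \emph{A heuristic asymptotic formula concerning the distribution of prime numbers}, Math. Comp. \textbf{16} (1962), 363--367.

\bibitem{BL} V. Bergelson and A. Leibman, \emph{Polynomial extensions of van der Waerden's and Szemer\'edi's theorems}, J. Amer. Math. Soc. \textbf{9} (1996), 725--753.

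\bibitem{BST} P.-Y. Bienvenu, X. Shao and J. Ter\"av\"ainen, \emph{A transference principle for systems of linear equations, and applications to almost twin primes}, Algebra Number Theory \textbf{17} (2023).

\bibitem{CFZ} D. Conlon, J. Fox and Y. Zhao, \emph{A relative Szemer\'edi theorem}, Geom. Funct. Anal. \textbf{25} (2015), 733--762.

\bibitem{FI} J. Friedlander and H. Iwaniec, \emph{Opera de Cribro}, Amer. Math. Soc. Colloq. Publ. \textbf{57}, 2010.

\bibitem{GT08} B. Green and T. Tao, \emph{The primes contain arbitrarily long arithmetic progressions}, Ann. of Math. \textbf{167} (2008), 481--547.

\bibitem{GT10} B. Green and T. Tao, \emph{Linear equations in primes}, Ann. of Math. \textbf{171} (2010), 1753--1850.

\bibitem{GT12a} B. Green and T. Tao, \emph{The quantitative behaviour of polynomial orbits on nilmanifolds}, Ann. of Math. \textbf{175} (2012), 465--540.

\bibitem{GT12b} B. Green and T. Tao, \emph{The M\"obius function is strongly orthogonal to nilsequences}, Ann. of Math. \textbf{175} (2012), 541--566.

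\bibitem{GTZ} B. Green, T. Tao and T. Ziegler, \emph{An inverse theorem for the Gowers $U^{s+1}[N]$-norm}, Ann. of Math. \textbf{176} (2012), 1231--1372.

\bibitem{Loeb} P. A. Loeb, \emph{Conversion from nonstandard to standard measure spaces and applications in probability theory}, Trans. Amer. Math. Soc. \textbf{211} (1975), 113--122.

\bibitem{MRSTT} K. Matom\"aki, M. Radziwi\l\l, X. Shao, T. Tao and J. Ter\"av\"ainen, \emph{Higher uniformity of arithmetic functions in short intervals II. Almost all intervals}, arXiv:2411.05770.

\bibitem{MRTTZ} K. Matom\"aki, M. Radziwi\l\l, T. Tao, J. Ter\"av\"ainen and T. Ziegler, \emph{Higher uniformity of bounded multiplicative functions in short intervals on average}, Ann. of Math. \textbf{197} (2023), 739--857.

\bibitem{MS} K. Matom\"aki and X. Shao, \emph{Vinogradov's three primes theorem with almost twin primes}, Compos. Math. \textbf{153} (2017), 1220--1256.

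\bibitem{MSTT} K. Matom\"aki, X. Shao, T. Tao and J. Ter\"av\"ainen, \emph{Higher uniformity of arithmetic functions in short intervals I. All intervals}, Forum Math. Pi \textbf{11} (2023), e29.

\bibitem{May} J. Maynard, \emph{Small gaps between primes}, Ann. of Math. \textbf{181} (2015), 383--413.

\bibitem{SS} A. Schinzel and W. Sierpi\'nski, \emph{Sur certaines hypoth\`eses concernant les nombres premiers}, Acta Arith. \textbf{4} (1958), 185--208.

\bibitem{Shao} X. Shao, \emph{Narrower arithmetic progressions in the primes}, arXiv:2611.23488.

\bibitem{ST} X. Shao and J. Ter\"av\"ainen, \emph{The Bombieri--Vinogradov theorem for nilsequences}, Discrete Anal. (2021), Paper No. 21.

\bibitem{TZ08} T. Tao and T. Ziegler, \emph{The primes contain arbitrarily long polynomial progressions}, Acta Math. \textbf{201} (2008), 213--305; corrected version, arXiv:math/0610050.

\bibitem{TZ15} T. Tao and T. Ziegler, \emph{Narrow progressions in the primes}, in Analytic Number Theory, Springer, 2015, 357--379.

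\bibitem{TZ18} T. Tao and T. Ziegler, \emph{Polynomial patterns in the primes}, Forum Math. Pi \textbf{6} (2018), e1.

\end{thebibliography}

\end{document}
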